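# Smooth Duality for Wasserstein-$p$ Distances: From Rio's Inequality to Exact Central Limit Constants for Markov Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Most methods of Gaussian approximation control expectations of smooth test functions. On the real line, Rio's inequality converts such control into a bound in Wasserstein-$p$ ($\mathcal W_p$) distance. We show that on $\mathbb R^d$ the distance $\mathcal W_p$ is always witnessed by one smooth test function, whose derivatives are governed by a local length scale. It follows that Rio's inequality $\mathcal W_p\le K\zeta_p^{1/p}$, with $\zeta_p$ the Zolotarev distance, holds for every real $p\ge1$ and every $d$. The best constant has order $p(1+d/p)^{(1/2-1/p)_+}$, uniformly in $p$ and $d$.

We then determine the leading term in the multivariate central limit theorem (CLT) for geometrically ergodic Markov chains. Under a $(p+2)$-moment condition, and with no non-lattice assumption, $\sqrt n$ times the $\mathcal W_p$ error converges for every $p\ge1$. The limit is the value of a transport problem that combines bias, skewness and arithmetic structure, and it has a closed form for $p=2$. To our knowledge, for $d\ge2$ this limit is new even for independent data.

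**Keywords:** Wasserstein distance, Zolotarev distance, central limit theorem, Markov chains, Edgeworth expansion

## 1. Introduction

Simulation output and the iterates of learning algorithms are routinely summarized by a Gaussian law. A quantitative CLT says how accurate this summary is. We measure accuracy by
$$\mathcal W_p(\mu,\nu)=\inf\{(\mathbb E|X-Y|^p)^{1/p}:\ X\sim\mu,\ Y\sim\nu\},\qquad p\ge1 .$$
For normalized sums of i.i.d. vectors with $p+2$ moments, the error is $\mathcal O(n^{-1/2})$. See Rio (2009) and Bobkov (2018) for $d=1$, and Raič (2018) and Bonis (2020) for $p=1$ and $p\ge2$ in general dimension. On the line, two further things are known: a reduction of $\mathcal W_p$ to smooth test functions, and the exact constant in front of $n^{-1/2}$. We establish both in every dimension, the second for Markov chains.

**Duality.** Rio (1998, 2009) proved that, for $d=1$,
$$\mathcal W_p(\mu,\nu)\le K\,\zeta_p(\mu,\nu)^{1/p}.\tag{1}$$
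This inequality underlies univariate $\mathcal W_p$ bounds under dependence, such as those of Liu and Austern (2023). Bołbotowski and Bouchitté (2025) extended it to $\mathbb R^d$ for $p=2$, with the optimal constant. Zhang and Xie (2026a), referring to Bobkov and Ledoux (2024), name the missing comparison for general $p$ as one of two main obstacles to multivariate CLT rates.

**Markov Chains.** For geometrically ergodic chains, Srikant (2025) obtained the $\mathcal W_1$ rate $n^{-1/2}\log n$. Zhang and Xie (2026a) removed the logarithm under more than three moments, and proved the rate $n^{-1/4}$ for $p\ge2$. They later reached $n^{-1/2}$ for uniformly ergodic chains with more than $2p$ moments (Zhang and Xie 2026b). All of these are upper bounds. Table 1 compares them with our result.

| Data | Order | Moments | Result |
|---|---|---|---|
| i.i.d., $d=1$ (Esseen 1958, Rio 2011) | $1\le p\le2$ | $p+2$ | limit of $\sqrt n\,\mathcal W_p$ |
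| i.i.d. (Bonis 2024) | $p\ge2$ | $p+2$ | asymptotic upper bound |
| Geometrically ergodic (Zhang and Xie 2026a) | $p=1$ | $>3$ | $\mathcal O(n^{-1/2})$ |
| Geometrically ergodic (Zhang and Xie 2026a) | $p\ge2$ | $p+2$ | $\mathcal O(n^{-1/4})$ |
| Uniformly ergodic (Zhang and Xie 2026b) | $p\ge2$ | $>2p$ | $\mathcal O(n^{-1/2})$ |
| Geometrically ergodic (Theorem 3) | $p\ge1$ | $p+2$ | limit of $\sqrt n\,\mathcal W_p$ |

*Table 1. Results on the CLT in $\mathcal W_p$. Every row but the first allows arbitrary $d$.*

### 1.1 Challenges in Several Dimensions

**Challenge 1.** Rio builds his test function from the two distribution functions. In $\mathbb R^d$ one has only a pair of nonsmooth Kantorovich potentials. Smoothing them at one fixed scale fails, because the distance that mass must travel varies without bound from place to place.

**Challenge 2.** On the line, exact constants come from the quantile coupling. In $\mathbb R^d$ the optimal coupling is not explicit. Moreover, skewness and lattice effects both displace the unnormalized sum by a distance of order one, so they must be optimized together.

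### 1.2 Our Contributions

**Contributions for Duality:**

- Theorem 1 produces a single smooth test function that captures $\mathcal W_p$ up to constants. It requires no matching of moments.
- Theorem 2 proves (1) for all $p$ and $d$, and finds the best constant up to a universal factor.
- Corollary 1 gives a Gaussian coupling for locally dependent sums with arbitrary covariance and optimal dimension dependence.

**Contributions for Markov Chains:**

- Theorem 3 identifies $\lim\sqrt n\,\mathcal W_p$. For time-homogeneous functionals, it contains the $n^{-1/2}$ bounds left open by Zhang and Xie (2026a).
- Corollary 2 evaluates the limit for $p=2$ and characterizes when the error is $o(n^{-1/2})$.

### 1.3 Related Work

**Probability Metrics.** Belili and Heinich (2000) compared the topologies of $\mathcal W_p$ and $\zeta_p$. Zighem (2026) bounds Wasserstein distances by negative Besov norms in a study of sliced distances. For fixed $d$ and non-integer $p$, the Hölder seminorm defining $\zeta_p$ is equivalent to a Besov seminorm, so such bounds are close relatives of (1). That equivalence fails at integer $p$ and does not track the dimension. Sharp dimension dependence for independent sums is studied by Fang et al. (2026). Optimal $\mathcal W_2$ rates for scalar dependent sequences appear in Dedecker et al. (2022) and Hafouta and Leppänen (2026).

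**Smoothing.** We combine the regularization of Lasry and Lions (1986) with gluing across scales in the manner of Whitney (1934). Inserting a smooth function between two bounds is a smooth selection problem, studied in fixed dimension by Fefferman et al. (2016). The threshold $p=2$ in Theorem 2 parallels the obstruction to second-order smoothing in Hilbert space found by Nemirovski and Semenov (1973).

**Expansions.** Our analysis of the chain adapts the Fourier operator method of Nagaev (1957). The arithmetic dichotomy is also standard in that method; see Hervé and Pène (2010). Expansions for smooth test functions go back to Götze and Hipp (1978). The final limit argument borrows the idea of two-scale convergence (Allaire 1992). We prove the versions that we need.

### 1.4 Notation

We write $|\cdot|$ for the Euclidean norm, $B(x,s)$ for a closed ball, and $\|X\|_p=(\mathbb E|X|^p)^{1/p}$. For a symmetric multilinear form, $|A|=\sup_{|e|=1}|A[e,\dots,e]|$, which equals its operator norm by Banach's theorem. For random vectors, $\mathcal W_p(X,Y)$ is the distance between their laws.

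Write $p=m+\alpha$ with $m$ an integer and $\alpha\in(0,1]$. Set
$$[\varphi]_p=\sup_{x\ne y}\frac{|\nabla^m\varphi(x)-\nabla^m\varphi(y)|}{|x-y|^\alpha},\qquad \zeta_p(\mu,\nu)=\sup_{[\varphi]_p\le1}\int\varphi\,d(\mu-\nu)\in[0,\infty].$$
The spectrum of a bounded function is the support of its Fourier transform. The letter $C$ denotes universal constants. For Markov chains, $c>0$ and the constants in $\lesssim$ may depend on the model and on fixed auxiliary parameters. They never depend on time indices or on the frequency scale $\lambda$.

## 2. Smooth Duality and Rio's Inequality

In this section, $\mu$ and $\nu$ are probability measures on $\mathbb R^d$ with finite $p$th moments.

### 2.1 A Smooth Test Function for $\mathcal W_p$

**Theorem 1 (Smooth Duality).** *Let $p\ge1$, let $J\ge p$ be an integer, and let $\varepsilon>0$. There are a bounded $\varphi\in C^\infty(\mathbb R^d)$ and a bounded $1$-Lipschitz function $r\ge\varepsilon$ such that*
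$$\mathcal W_p^p(\mu,\nu)\le\int\varphi\,d(\mu-\nu)+2\varepsilon^p,\qquad \|r\|_{L^p(\nu)}\le3\mathcal W_p(\mu,\nu)+\varepsilon,\tag{2}$$
$$|\nabla^j\varphi|\le C^p(CJ)^j(1+d/J)^{(j-2)_+/2}\,r^{p-j},\qquad 1\le j\le J.\tag{3}$$

The function $r$ plays the role of a local transport distance. Only constants are lost in Theorem 1. Indeed, if $r$ is $1$-Lipschitz and $|\nabla\varphi|\le Br^{p-1}$, then integration along an optimal coupling and Hölder's inequality give
$$\Big|\int\varphi\,d(\mu-\nu)\Big|\le B\,\mathcal W_p(\mu,\nu)\big(\|r\|_{L^p(\nu)}+\mathcal W_p(\mu,\nu)\big)^{p-1}.\tag{4}$$
The proof is outlined in Section 3 and given in Appendix A.

### 2.2 Rio's Inequality in Every Dimension

**Theorem 2 (Multivariate Rio Inequality).** *Let $K(p,d)$ be the least $K$ for which (1) holds for all $\mu,\nu$ on $\mathbb R^d$. For all real $p\ge1$ and all $d\ge1$,*
$$C^{-1}p\Big(1+\frac dp\Big)^{(\frac12-\frac1p)_+}\le K(p,d)\le C\,p\Big(1+\frac dp\Big)^{(\frac12-\frac1p)_+}.$$

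Thus (1) is dimension-free exactly when $p\le2$. For fixed $p>2$, the largest possible ratio $\mathcal W_p^p/\zeta_p$ has order $d^{(p-2)/2}$. The proof is in Appendix B.

### 2.3 An Application to Locally Dependent Data

Theorem 2 turns any Zolotarev bound into a coupling. For example, consider a family with a dependence graph, meaning that disjoint sets of vertices with no edge between them index independent subfamilies.

**Corollary 1.** *Let $X_1,\dots,X_n$ be centered vectors with a dependence graph whose closed neighborhoods have at most $\Delta$ vertices. Then $S=\sum_iX_i$ satisfies*
$$\mathcal W_3^3\big(S,\mathcal N(0,\operatorname{Var}S)\big)\le C\sqrt d\,\Delta^2\sum_i\mathbb E|X_i|^3 .$$
*The factor $\sqrt d\,\Delta^2$ has optimal order for all $d$ and $\Delta$.*

No lower bound on the covariance is assumed. The proof is in Appendix B.3.

## 3. Technical Overview of Smooth Duality

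Kantorovich duality gives nearly optimal potentials with $f(x)-g(y)\le|x-y|^p$. Any $\varphi$ lying between $f$ and $g$ does at least as well as the pair $(f,g)$. We construct such a $\varphi$, up to an error $\varepsilon^p$, in three steps.

**Step 1: A local scale.** We replace $f,g$ by envelopes $F<G$. The scale $r$ is the largest $1$-Lipschitz minorant of $(G-F)^{1/p}$.

**Step 2: A rough selection.** We choose a function $v$ that stays at distance $r^p/3$ from both envelopes. It oscillates by at most $(Cr)^p$ on balls of radius $r$.

**Step 3: Smoothing.** We smooth $v$ separately on each region where $r$ has a given dyadic size, and glue the results. The smoothing must respect the local range of $v$. The next lemma does so, and it provides two derivatives at no cost in the dimension.

**Lemma 1.** *Let $J\ge1$ be an integer and put $\tau=(1+d/J)^{1/2}$. Suppose that $v:\mathbb R^d\to\mathbb R$ has oscillation at most $\Omega$ on $B(x,2s)$ for every $x$ in a set $A$. There is a $C^\infty$ function $\tilde v$ on an open neighborhood of $A$ such that, for $x\in A$ and $1\le j\le J$,*
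$$\inf_{B(x,s)}v\le\tilde v(x)\le\sup_{B(x,s)}v,\qquad|\nabla^j\tilde v(x)|\le\Omega\,(CJ/s)^j\tau^{(j-2)_+}.$$

## 4. Exact Central Limit Constants for Markov Chains

Let $(x_i)_{i\ge0}$ be a Markov chain with kernel $P$ on a countably generated state space $\mathcal X$. We use the drift condition of Zhang and Xie (2026a).

**Assumption 1.** *The kernel is $\psi$-irreducible and aperiodic. Some $V:\mathcal X\to[1,\infty)$ satisfies $PV\le\lambda_0V+L\mathbf 1_{\mathcal C}$, where $\lambda_0<1$, $L<\infty$ and $\mathcal C$ is petite. Also, $\mathbb EV(x_0)<\infty$.*

Let $\pi$ be the stationary law. Fix $p\ge1$ and $h:\mathcal X\to\mathbb R^d$ with $\pi(h)=0$ and $|h|^{p+2}\le V$. Put
$$S_n=\sum_{i=0}^{n-1}h(x_i),\qquad\Sigma_n=\frac1n\operatorname{Var}S_n.$$
The bias, covariance and skewness of the sum are
$$b=\lim\mathbb ES_n,\qquad\Sigma=\lim\Sigma_n,\qquad\kappa=\lim\frac1n\mathbb E(S_n-\mathbb ES_n)^{\otimes3}.$$

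Let $H$ be the set of *resonant* frequencies. These are the $t\in\mathbb R^d$ for which some $\theta\in\mathbb R$ and some measurable complex $w$ with $|w|=1$ satisfy
$$e^{it\cdot h(x_0)}w(x_1)=e^{i\theta}w(x_0)\quad\text{a.s. when }x_0\sim\pi.\tag{5}$$
For a full-rank lattice $\Lambda$, write $\Lambda^*=\{t:t\cdot\Lambda\subset2\pi\mathbb Z\}$ and $\mathbb T=\mathbb R^d/\Lambda$.

**Lemma 2.** *The limits $b,\Sigma,\kappa$ exist, and $\Sigma_n=\Sigma+\mathcal O(1/n)$. Suppose that $\Sigma\succ0$. Then $H$ is a discrete group, and there is $a\in\mathbb R^d$ such that every $t\in H$ satisfies (5) with $\theta=t\cdot a$. For any full-rank lattice with $\Lambda^*\supset H$, there is a probability measure $\rho$ on $\mathbb T$ such that*
$$\big(S_n/\sqrt n,\ S_n-na\bmod\Lambda\big)\Rightarrow\mathcal N(0,\Sigma)\otimes\rho.\tag{6}$$
*If $H=\{0\}$, then $\rho$ is uniform.*

### 4.1 The Limit in Wasserstein-$p$ Distance

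Fix $a,\Lambda,\rho$ as in Lemma 2. Call a random triple $(Z,U,D)\in\mathbb R^d\times\mathbb T\times\mathbb R^d$, with $D$ integrable, *admissible* if:

1. $Z\sim\mathcal N(0,\Sigma)$, and $U$ is uniform and independent of $Z$.
2. $U+D\bmod\Lambda$ has law $\rho$ and is independent of $Z$.
3. For every $g\in C_c^\infty(\mathbb R^d)$,
$$\mathbb E[D\cdot\nabla g(Z)]=\mathbb E\Big[b\cdot\nabla g(Z)+\frac16\sum_{i,j,k}\kappa_{ijk}\partial_{ijk}g(Z)\Big].\tag{7}$$

Here $Z$ is the position of a Gaussian point at scale $\sqrt n$, $U$ is its position within a lattice cell, and $D$ is its displacement. Condition 2 creates the fine structure of $S_n$. Condition 3 creates its bias and skewness.

**Theorem 3 (Exact Wasserstein-$p$ CLT Constant).** *Let $p\ge1$. Under Assumption 1, if $\pi(h)=0$, $|h|^{p+2}\le V$ and $\Sigma\succ0$, then*
$$\lim_{n\to\infty}\sqrt n\;\mathcal W_p\big(S_n/\sqrt n,\ \mathcal N(0,\Sigma)\big)=\mathsf C_p:=\inf\{\|D\|_p:(Z,U,D)\text{ admissible}\}<\infty .$$
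*The same limit holds with $\Sigma_n$ in place of $\Sigma$.*

### 4.2 Evaluating the Constant

By Gaussian integration by parts, the right side of (7) equals $\mathbb E[v_*(Z)\cdot\nabla g(Z)]$, where
$$v_*(z)_i=b_i+\frac16\sum_{j,k}\kappa_{ijk}\big((\Sigma^{-1}z)_j(\Sigma^{-1}z)_k-(\Sigma^{-1})_{jk}\big).$$
Let $\mathcal V$ be the set of vector fields $v$ for which $D=v(Z)$ is integrable and satisfies (7).

**Corollary 2.** *In the setting of Theorem 3:*

*(a) If $\rho$ is uniform, then $\mathsf C_p=\inf_{v\in\mathcal V}\|v(Z)\|_p$.*

*(b) In an orthonormal eigenbasis of $\Sigma$, with eigenvalues $\lambda_1,\dots,\lambda_d$,*
$$\mathsf C_2^2=|b|^2+\frac16\sum_{i,j,k}\frac{\kappa_{ijk}^2}{\lambda_i\lambda_j+\lambda_j\lambda_k+\lambda_k\lambda_i}+\mathcal W_{2,\mathbb T}^2(\mathrm{Unif},\rho),$$
*where the last distance is taken on the flat torus.*

*(c) $\mathsf C_p=0$ if and only if $b=0$, $\kappa=0$ and $\rho$ is uniform.*

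**Example 1 (Lattice Walks).** Independent data are covered by taking $h(x)=x$ and $V=1+|x|^{p+2}$. Suppose that the differences of support points generate a full-rank lattice $\Lambda$. Then $\rho$ is a point mass, and the last term in (b) is the mean of $|y|^2$ over the Voronoi cell of $\Lambda$. For simple random walk on $\mathbb Z^d$, $\Lambda$ is the checkerboard lattice. Its second moment (Conway and Sloane 1999, Chapter 21) gives
$$\lim_{n\to\infty}n\,\mathcal W_2^2\big(S_n/\sqrt n,\ \mathcal N(0,I_d/d)\big)=\frac d{12}+\frac1{2(d+1)}.$$

**Example 2 (A Multivariate Effect).** Take i.i.d. vectors in $\mathbb R^2$ whose coordinates are i.i.d., standardized, skewed and non-lattice. Then $v_*$ is proportional to $(z_1^2-1,z_2^2-1)$. For $p>1$, a minimizer $v$ in (a) must make $|v|^{p-2}v$ curl-free, and $v_*$ does so only for $p=2$. Hence, for every other $p>1$, the limit is strictly smaller than $\|v_*(Z)\|_p$, the direct analogue of the univariate constant.

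## 5. Technical Overview of the Markov Chain Limit

Write $G_n=\sqrt nZ$. The quantity in Theorem 3 is then $\mathcal W_p(S_n,G_n)$.

Fix $\varepsilon\in(0,1]$ and $B<\infty$. Call $(\varphi,r)$ a *regular pair* if both functions are bounded, $\varphi$ is smooth, $r\ge\varepsilon$ is $1$-Lipschitz, and
$$|\nabla^j\varphi|\le Br^{p-j}\qquad\text{for }1\le j\le\lceil p\rceil+1.$$
Theorem 1 produces such pairs with $B=B(p,d)$.

Let $\Psi$ be a real, even Schwartz function whose Fourier transform equals $1$ on $B(0,1)$ and vanishes outside $B(0,2)$. Put $\Psi_\lambda(y)=\lambda^d\Psi(\lambda y)$. For a small fixed $\eta>0$, split $\varphi$ into
$$\varphi^\flat=\varphi*\Psi_\eta,\qquad\varphi^\sharp=\varphi-\varphi^\flat.$$
Uniformly over regular pairs,
$$[\varphi]_p\lesssim1,\qquad|\varphi^\sharp|+|\nabla\varphi^\sharp|\lesssim1,\qquad|\nabla\varphi^\flat|+|\nabla^2\varphi^\flat|\lesssim r^{p-1}.\tag{8}$$
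The first bound is immediate for $p=1$, and otherwise follows from the computation in Appendix B.1. The second follows from Taylor's formula, because the moments of $\Psi$ of positive order vanish and $\nabla^{\lceil p\rceil+1}\varphi$ is uniformly bounded. The third uses $r(x-y)\lesssim r(x)(1+|y|)$.

**Step 1: Low Frequencies.** Appendix C proves the following expansion.

**Proposition 1.** *For every sufficiently small $\eta$, uniformly over regular pairs,*
$$\mathbb E\varphi^\flat(S_n)=\mathbb E\varphi(G_n)+\mathbb E[\nabla\varphi(G_n)\cdot v_*(Z)]+o\big(\|r(G_n)\|_p^{p-1}\big).$$

Apply Theorem 1 to the laws of $S_n$ and $G_n$ with $\varepsilon=1$. Proposition 1 and (8) give $\mathcal W_p^p(S_n,G_n)\lesssim(1+\mathcal W_p(S_n,G_n))^{p-1}$. Therefore
$$\sup_n\mathcal W_p(S_n,G_n)<\infty.\tag{9}$$

**Step 2: High Frequencies.** Identify $\mathbb T$ with a half-open fundamental parallelepiped $Q$. Let $[y]_n$ be the point of $na+\Lambda$ with $y-[y]_n\in Q$. Appendix D proves the following local limit theorem.

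**Proposition 2.** *Let $U'\sim\rho$ be independent of $Z$. Then $\mathbb Ef(S_n)-\mathbb Ef([G_n]_n+U')\to0$, uniformly over $1$-Lipschitz functions with $|f|\le1$.*

**Step 3: Building the Coupling.** An admissible triple defines a candidate $T_n=[G_n]_n+U+D$. Its distance from $G_n$ is at most $\|D\|_p+o(1)$. A second application of Theorem 1 shows that $\mathcal W_p(S_n,T_n)\to0$. The constants lost in Theorem 1 are harmless here, since they multiply a vanishing quantity. The matching lower bound comes from limits of optimal couplings. Details are in Appendix E.

## 6. Conclusion

We have reduced $\mathcal W_p$ on $\mathbb R^d$ to smooth test functions, found the order of the best constant in Rio's inequality, and computed the leading term of the CLT error for geometrically ergodic chains. Several questions remain.

- Theorem 3 fixes $d$ and $h$, and gives no speed of convergence to $\mathsf C_p$.
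- Step 3 uses the chain only through (6) and Propositions 1 and 2. Analogues for random fields or subgeometric chains would give their exact constants.
- Theorem 2 determines $K(p,d)$ only up to a universal factor.

## Appendix A. Proof of Theorem 1

### A.1 Proof of Lemma 1

By scaling, take $s=3$ and $\Omega=1$. Let $k$ be a smooth probability density supported in the unit ball, to be chosen below. Define
$$w(y)=\inf_{|z-y|\le1}\{v(z)+|y-z|^2\},\qquad u(x)=\sup_{|y-x|\le1}\{w(y)-2|x-y|^2\},\qquad\tilde v=u*k.$$
Each operation returns a value between the infimum and supremum of its input over a unit ball. This proves the first claim.

On $B(x_0,3)$ with $x_0\in A$, the function $\tilde v$ depends only on the values of $v$ in $B(x_0,6)$. We may therefore assume that $v$ has oscillation at most $1$ on all of $\mathbb R^d$. The constraints in the definitions of $w$ and $u$ can then be dropped.

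Now $w-|\cdot|^2$ is concave and $u+2|\cdot|^2$ is convex. Moreover,
$$u(x)-2|x|^2=\sup_y\{w(y)-|y|^2-|y-2x|^2\}$$
is concave, being a partial supremum of a jointly concave function. Hence $\nabla u$ exists and is $4$-Lipschitz. Since $u$ has oscillation at most $1$, also $|\nabla u|\le3$.

It remains to choose $k$. Take a smooth $\theta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1,\infty)$, with $|\theta^{(i)}|\le(CJ)^i$ for $i\le J$. It is obtained by convolving an indicator with $J$ uniform densities of width $1/(2J)$ and one narrow smooth density. For $\chi(y)=\theta(|y|^2)$, a unit vector $e$ and $j\le J$, Faà di Bruno's formula gives
$$|\partial_e^j\chi|\le\sum_{i\le j/2}\frac{j!}{i!(j-2i)!}2^{j-2i}(CJ)^{j-i}\le(C'J)^j,$$
because $j!/(i!(j-2i)!)\le2^jJ^i$.

Let $\gamma$ be the density of $\mathcal N(0,I_d/(16d))$, and put $k=\chi\gamma/\int\chi\gamma$. Markov's inequality gives $\int\chi\gamma\ge3/4$. The $L^2$ norms of the Hermite polynomials give $\|\partial_e^i\gamma\|_{L^1}\le(4\sqrt d)^i\sqrt{i!}$. By Leibniz's rule,
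$$\|\partial_e^jk\|_{L^1}\le2(4\sqrt{dJ}+C'J)^j\le2(CJ\tau)^j.$$
Finally, $|\nabla\tilde v|\le3$, and $\partial_e^j\tilde v=\partial_e^2u*\partial_e^{j-2}k$ for $j\ge2$. ∎

### A.2 Main Proof

Write $\mathcal W=\mathcal W_p(\mu,\nu)$. By Kantorovich duality (Villani 2009, Theorem 5.10), there are bounded continuous $f,g$ with
$$f(x)-g(y)\le|x-y|^p,\qquad\int f\,d\mu-\int g\,d\nu\ge(\mathcal W^p-\varepsilon^p)_+ .$$
The first part of (2) therefore holds for any $\varphi$ with $f-\varepsilon^p\le\varphi\le g$.

**Step 1: The scale.** Define the bounded Borel functions
$$F(x)=\sup_y\{f(y)-(3|x-y|)^p\}-\varepsilon^p,\qquad G(x)=\inf_y\{g(y)+(3|x-y|)^p\}.$$
Since $|y-y'|\le3\max\{|y-x|,|x-x'|,|x'-y'|\}$, we have
$$F(x)-G(x')\le(3|x-x'|)^p-\varepsilon^p.\tag{10}$$
Thus $\delta=(G-F)^{1/p}\ge\varepsilon$. Put
$$r(x)=\inf_y\{\delta(y)+|x-y|\}.$$
This function is $1$-Lipschitz and satisfies $\varepsilon\le r\le\delta$. An optimal coupling gives $\int F\,d\nu\ge\int f\,d\mu-3^p\mathcal W^p-\varepsilon^p$. Since $G\le g$, we get $\int\delta^p\,d\nu\le3^p\mathcal W^p+\varepsilon^p$. This proves the second part of (2).

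**Step 2: The selection.** For each $x$, choose $y_x$ with $\delta(y_x)+|x-y_x|\le2r(x)$. Let $v(x)$ be the point of the nonempty interval
$$[F(x)+r(x)^p/3,\ G(x)-r(x)^p/3]$$
nearest to $F(y_x)$. We will not need $v$ to be measurable. By (10),
$$F(x)-F(y_x)\le(3|x-y_x|)^p+\delta(y_x)^p\le(6r(x))^p,\qquad F(y_x)-G(x)\le(6r(x))^p.$$
Hence $|v(x)-F(y_x)|\le(7r(x))^p$. Again by (10),
$$|F(y_x)-F(y_{x'})|\le\big(3|y_x-y_{x'}|+\delta(y_x)+\delta(y_{x'})\big)^p\le\big(3|x-x'|+6r(x)+6r(x')\big)^p.$$
Together these give
$$|v(x)-v(x')|\le\big(3|x-x'|+13r(x)+13r(x')\big)^p.\tag{11}$$

**Step 3: Smoothing at one scale.** For $R\in2^{\mathbb Z}$, put $A_R=\{3R/8\le r\le5R/4\}$ and $s=R/32$. By (11), Lemma 1 applies to $v$ on $A_R$ with $\Omega=(35R)^p$. Call the result $v_R$.

If $x\in A_R$ and $|x'-x|\le s$, then $r(x')\ge11s$, and so $(3s)^p\le r(x')^p/3$. Therefore
$$v(x')\ge F(x')+(3s)^p\ge f(x)-\varepsilon^p,\qquad v(x')\le G(x')-(3s)^p\le g(x).$$
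It follows that $f-\varepsilon^p\le v_R\le g$ on $A_R$.

**Step 4: Gluing.** Apply Lemma 1 to $\mathbf 1_{\{r\le R\}}$ on $\mathbb R^d$ with radius $R/4$. The result $\chi_R$ takes values in $[0,1]$. It equals $1$ where $r\le3R/4$ and $0$ where $r>5R/4$. The functions $\psi_R=\chi_R-\chi_{R/2}$ are therefore nonnegative, supported in $A_R$, and sum to one. Only finitely many are nonzero. Set
$$\varphi=\sum_R\psi_Rv_R.$$
Then $\varphi$ is smooth and $f-\varepsilon^p\le\varphi\le g$.

Fix $x$. It lies in at most two of the closed sets $A_R$. For those, $4r(x)/5\le R\le8r(x)/3$ and $|v_R(x)-v(x)|\le(35R)^p$. Differentiate $\varphi-v(x)=\sum_R\psi_R(v_R-v(x))$, treating $v(x)$ as a constant. Since $(i-2)_++(j-i-2)_+\le(j-2)_+$, Leibniz's rule bounds the $j$th derivative of each summand at $x$ by
$$(35R)^p(CJ/R)^j\tau^{(j-2)_+}.$$
This proves (3). ∎

## Appendix B. Proofs of Theorem 2 and Corollary 1

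Kantorovich–Rubinstein duality gives $K(1,d)=1$. Let $p=m+\alpha>1$.

### B.1 Upper Bound

Suppose that $|\nabla^j\varphi|\le L_jr^{p-j}$ for $j=m,m+1$, with $L_m\le L_{m+1}$. Put $t=|x-y|$.

If $t\ge r(x)/2$, then $r(y)\le3t$, so $|\nabla^m\varphi(x)-\nabla^m\varphi(y)|\le5L_mt^\alpha$.

Otherwise $r$ lies between $r(x)/2$ and $3r(x)/2$ on the segment from $x$ to $y$. The same difference is then at most
$$\min\{3L_mr(x)^\alpha,\ 2L_{m+1}r(x)^{\alpha-1}t\}\le3L_m^{1-\alpha}L_{m+1}^\alpha t^\alpha.$$

Hence $[\varphi]_p\le5L_m^{1-\alpha}L_{m+1}^\alpha$. For the function of Theorem 1 with $J=m+1\in[p,2p]$, this gives
$$[\varphi]_p\le(Cp)^p(1+d/p)^{(p-2)_+/2}.$$
Insert this in (2) and let $\varepsilon\to0$.

### B.2 Lower Bound

Suppose that $\mu,\nu$ are supported in the unit ball and have equal moments up to order $m$. Taylor's formula gives $\zeta_p(\mu,\nu)\le2/m!$. Note also that $(m!)^{1/p}\ge p/C$.

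**The factor $p$.** Let $\ell_0,\dots,\ell_m$ be the Lagrange polynomials for the nodes $-i/m$, $0\le i\le m$. Then
$$\sum_i|\ell_i(1)|\le\sum_i\frac{(2m)^m}{i!(m-i)!}\le(4e)^m.$$
The signed measure $\delta_1-\sum_i\ell_i(1)\delta_{-i/m}$ annihilates polynomials of degree at most $m$. Normalize its positive and negative parts to obtain $\mu$ and $\nu$. Then $\mu(\{1\})\ge(4e)^{-m}$, while $\nu$ is supported in $[-1,0]$. So $\mathcal W_p(\mu,\nu)\ge1/(4e)$. Placing this example on a line gives $K(p,d)\ge p/C$. This suffices when $p\le2$ or $d<m$.

**The dimension factor.** Let $p>2$ and $d\ge m$. A maximal $1/4$-separated subset of the unit ball of $\mathbb R^m$ has at least $4^m$ points. Polynomials of degree at most $m$ on $\mathbb R^m$ form a space of dimension $\binom{2m}m<4^m$. Hence some nonzero signed measure on this set annihilates them. Normalize its positive and negative parts to obtain $\mu$ and $\nu$.

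Take $N=\lfloor d/m\rfloor\ge(1+d/p)/3$. The supports of $\mu^{\otimes N}$ and $\nu^{\otimes N}$ are at distance at least $\sqrt N/4$. Replacing one factor at a time gives $\zeta_p(\mu^{\otimes N},\nu^{\otimes N})\le2N/m!$. Thus $K(p,d)\ge pN^{1/2-1/p}/C$. ∎

### B.3 Proof of Corollary 1

We bound $\zeta_3$ by the argument of Barbour et al. (1989). Let $A=\operatorname{Var}S$, $G\sim\mathcal N(0,A)$ and $[\varphi]_3\le1$. The function
$$g(x)=-\int_0^\infty\big(\mathbb E\varphi(e^{-t}x+\sqrt{1-e^{-2t}}G)-\mathbb E\varphi(G)\big)dt$$
satisfies $[g]_3\le1/3$ and $\operatorname{tr}(A\nabla^2g)-x\cdot\nabla g=\varphi-\mathbb E\varphi(G)$.

Let $N_i$ be the closed neighborhood of $i$. Let $Y_i$ and $Y_{ij}$ be the sums of the $X_k$ over $N_i$ and $N_i\cup N_j$. With $\vartheta$ an independent uniform variable on $[0,1]$,
$$\mathbb E[S\cdot\nabla g(S)]=\sum_i\sum_{j\in N_i}\mathbb E[X_i^\top\nabla^2g(S-\vartheta Y_i)X_j].$$
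Replace the Hessian by $\nabla^2g(S-Y_{ij})$, which is independent of $(X_i,X_j)$. Factor the expectation, and then replace this Hessian by $\nabla^2g(S)$. The result is $\mathbb E\operatorname{tr}(A\nabla^2g(S))$, and the total error is at most
$$\sum_i\sum_{j\in N_i}\sum_{k\in N_i\cup N_j}\|X_i\|_3\|X_j\|_3\|X_k\|_3\le C\Delta^2\sum_i\mathbb E|X_i|^3 .$$
Theorem 2 now gives the bound.

For optimality, attach an independent random sign to each coordinate vector and repeat each signed vector $\Delta$ times. Then $S\in\{\pm\Delta\}^d$, and both sides have order $\Delta^3d^{3/2}$. ∎

## Appendix C. Proof of Proposition 1

By Theorems 14.3.7 and 15.0.1 of Meyn and Tweedie (2009), Assumption 1 gives $\pi(V)<\infty$ and some $q\in(0,1)$ such that
$$|P^nf-\pi(f)|\lesssim q^nV\qquad\text{whenever }|f|\le V.\tag{12}$$
Hölder's inequality for the measure $|P^n(x,\cdot)-\pi|$ gives the same statement with $V^\theta$ and $q^\theta$, for any $\theta\in(0,1]$. Put $k=\lfloor p\rfloor+2$ and $\bar V=V^{1/(p+2)}$.

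### C.1 A Formal Expansion

**Lemma 3.** *There are real polynomials $\Theta(z)=\sum_{|\alpha|\le k}\theta_\alpha z^\alpha$ and $e_n(x,z)=\sum_{|\alpha|\le k}e_{n,\alpha}(x)z^\alpha$, with constant terms $1$ and with $e_0=1$, such that*
$$\Theta(z)e_{n+1}(x,z)=e^{z\cdot h(x)}Pe_n(x,z)\quad\text{up to terms of degree}>k.\tag{13}$$
*Each sequence $(e_{n,\alpha})_n$ converges geometrically in the norm $\sup|\cdot|/\bar V^{|\alpha|}$.*

*Proof.* For a multi-index $\alpha\ne0$, equation (13) reads $e_{n+1,\alpha}=Pe_{n,\alpha}+R_{n,\alpha}-\theta_\alpha$, where
$$R_{n,\alpha}=\sum_{0<\beta\le\alpha}\frac{h^\beta}{\beta!}Pe_{n,\alpha-\beta}-\sum_{0<\beta<\alpha}\theta_\beta e_{n+1,\alpha-\beta}.$$
By induction on $|\alpha|$, the functions $R_{n,\alpha}$ converge geometrically in the stated norm to some $R_\alpha$. Choose $\theta_\alpha=\pi(R_\alpha)$. Then
$$e_{n,\alpha}=\sum_{j<n}P^j(R_\alpha-\theta_\alpha)+\sum_{j<n}P^{n-1-j}(R_{j,\alpha}-R_\alpha),$$
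and both sums converge geometrically by (12) for $\bar V^{|\alpha|}$. ∎

Let $\bar e_n(z)=\mathbb Ee_n(x_0,z)$, which converges geometrically to a polynomial $\bar e_\infty$. Iterating (13) shows that the cumulant series of $S_n$ agrees with $n\log\Theta+\log\bar e_n$ up to degree $k\ge3$. The linear coefficient of $\Theta$ is $\pi(h)=0$. This proves the first sentence of Lemma 2, and it gives
$$\log\Theta(z)=\tfrac12z^\top\Sigma z+\tfrac16\kappa[z,z,z]+\mathcal O(|z|^4),\qquad\bar e_\infty(z)=1+b\cdot z+\mathcal O(|z|^2).\tag{14}$$
From now on $\Sigma\succ0$. Take $\eta\le1$ so small that $0<|\Theta(it)|\le e^{-c|t|^2}$ for $|t|\le4\eta$.

### C.2 One Frequency Band

Let $\mathcal B_\lambda$ consist of the measurable $F:\mathcal X\times\mathbb R^d\to\mathbb C$ such that
$$\|F\|:=\sup_{x,y}|F(x,y)|/V(x)<\infty$$
and each $F(x,\cdot)$ is continuous with spectrum in $\{\lambda/2\le|t|\le2\lambda\}$. Define
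$$\mathcal TF(x,y)=\int P(x,dx')\,F(x',y+h(x)).$$
Then $\mathcal T^nF(x,y)=\mathbb E_xF(x_n,y+S_n)$. The operator $\mathcal T$ preserves $\mathcal B_\lambda$, and its powers are uniformly bounded.

**Lemma 4.** *For small enough $\eta$, the following hold for all $0<\lambda\le\eta$.*

*(i) $\|\mathcal T^nF\|\lesssim e^{-cn\lambda^2}\|F\|$ for $F\in\mathcal B_\lambda$.*

*(ii) Put $\mathcal E_n(u)=\mathbb Eu(S_n)-(\bar e_n(\partial)\Theta(\partial)^nu)(0)$. There is a function $\omega(\lambda)$, tending to $0$ as $\lambda\to0$, such that every $u\in\mathcal B_\lambda$ depending only on $y$ satisfies*
$$|\mathcal E_n(u)|\lesssim\lambda^{p+2}\|u\|_\infty\min\{ne^{-cn\lambda^2},\ 1+n\omega(\lambda)\}.$$

*Proof.* Let $u\in\mathcal B_\lambda$ depend only on $y$, with $\|u\|_\infty\le1$. Bernstein's inequality gives $|\nabla^ju|\lesssim\lambda^j$. We also have
$$\|\Theta(\partial)^ju\|_\infty\lesssim e^{-cj\lambda^2}.\tag{15}$$
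To see this, take a smooth cutoff $\chi$ supported in $\{1/4\le|t|\le4\}$ and equal to $1$ near $\{1/2\le|t|\le2\}$. Since $\Theta$ has no linear term, the derivatives of order $N$ of $\chi(t)\Theta(i\lambda t)^j$ are $\mathcal O((1+j\lambda^2)^Ne^{-cj\lambda^2})$. After decreasing $c$, its inverse Fourier transform therefore has $L^1$ norm $\mathcal O(e^{-cj\lambda^2})$.

**The one-step error.** Define
$$\mathcal R_ju(x,y)=\sum_\alpha Pe_{j,\alpha}(x)\,\partial^\alpha u(y+h(x))-e_{j+1}(x,\partial)\Theta(\partial)u(y).$$
Expand $\partial^\alpha u(y+h)$ to order $k-|\alpha|$. The remainder is $\mathcal O(\lambda^k|h|^{k-|\alpha|}\min\{1,\lambda|h|\})$. By (13), all terms of degree at most $k$ cancel. The remaining polynomial terms are $\mathcal O(\lambda^{k+1}\bar V^k)$. Thus
$$|\mathcal R_ju|\lesssim(\lambda\bar V)^k\min\{1,\lambda\bar V\}=:\lambda^{p+2}V_\lambda.\tag{16}$$
Since $k\le p+2<k+1$, we have $V_\lambda\le V$ and $V_\lambda\to0$ pointwise. Hence $\omega(\lambda):=\pi(V_\lambda)\to0$.

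Telescoping gives
$$\mathcal T^nu-e_n(\cdot,\partial)\Theta(\partial)^nu=\sum_{j<n}\mathcal T^{n-1-j}\mathcal R_j\Theta(\partial)^ju.\tag{17}$$
In particular, $\|\mathcal T^nu\|\lesssim e^{-cn\lambda^2}+n\lambda^{p+2}$.

**Proof of (i).** Let $\|F\|\le1$ and $\bar F(y)=\pi(F(\cdot,y))$. By (12) and Bernstein's inequality,
$$|\mathcal T^\ell F-\bar F|\lesssim q^\ell V+B_{\ell,\lambda},\qquad B_{\ell,\lambda}(x):=\mathbb E_x[V(x_\ell)\min\{1,\lambda|S_\ell|\}].$$
Here $B_{\ell,\lambda}\lesssim V$, and $\pi(B_{\ell,\lambda})\to0$ as $\lambda\to0$ for each fixed $\ell$. Apply $\mathcal T^j$, using (12) for $B_{\ell,\lambda}$ and the bound after (17) for $\bar F$. This yields
$$\|\mathcal T^{j+\ell}F\|\lesssim q^\ell+\pi(B_{\ell,\lambda})+q^j+e^{-cj\lambda^2}+j\lambda^{p+2}.$$
Take $j=\lceil A/\lambda^2\rceil$. Choose $A$ and $\ell$ large, and then $\eta$ small. We obtain $\|\mathcal T^{j+\ell}F\|\le1/2$ for all $\lambda\le\eta$. Iteration proves (i).

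**Proof of (ii).** Evaluate (17) at $(x_0,0)$ and take expectations. Part (i), (15) and (16) give the first bound. The second follows from (15), (16) and $\mathbb EV_\lambda(x_j)\lesssim\omega(\lambda)+q^j$. ∎

### C.3 Main Proof

Let $(\varphi,r)$ be regular. Subtracting a constant, assume that $\varphi(0)=0$.

**Summing the bands.** For $\lambda\in\{\eta,\eta/2,\dots\}$, the function $\varphi*(\Psi_\lambda-\Psi_{\lambda/2})$ lies in $\mathcal B_\lambda$. Its supremum is $\mathcal O(\lambda^{-p})$, because $[\varphi]_p\lesssim1$ and all moments of the kernel vanish.

The functional $\mathcal E_n$ annihilates constants. Since $\varphi$ is bounded, every derivative of $\varphi*\Psi_\lambda$ tends uniformly to zero as $\lambda\to0$. So $\mathcal E_n(\varphi*\Psi_\lambda)\to0$ for fixed $n$. Lemma 4(ii) therefore gives
$$|\mathcal E_n(\varphi^\flat)|\lesssim\sum_\lambda\min\{n\lambda^2e^{-cn\lambda^2},\ \lambda^2+n\lambda^2\omega(\lambda)\}\longrightarrow0.$$
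Indeed, the terms with $n\lambda^2\notin[1/M,M]$ sum to $\mathcal O(1/M)$. There are $\mathcal O(\log M)$ other terms, and they tend to zero.

**The main term.** We have
$$(\bar e_n(\partial)\Theta(\partial)^n\varphi^\flat)(0)=\int\varphi(\sqrt nz)g_n(z)\,dz,$$
where, with $\sigma=n^{-1/2}$,
$$\int e^{it\cdot z}g_n(z)\,dz=\bar e_n(i\sigma t)\,\hat\Psi(\sigma t/\eta)\exp\big(\sigma^{-2}\log\Theta(i\sigma t)\big).$$
Replacing $\bar e_n$ by $\bar e_\infty$ costs a geometrically small error in every Schwartz seminorm. The right side is then smooth in $(\sigma,t)\in[0,1]\times\mathbb R^d$. Each of its derivatives is bounded by a polynomial in $|t|$ times $e^{-c|t|^2}$. Taylor's formula in $\sigma$, to order $N=\lceil p\rceil$, writes it as
$$e^{-t^\top\Sigma t/2}\Big(1+\sum_{j=1}^N\sigma^j\Pi_j(it)\Big)+\mathcal O(\sigma^{N+1})$$
in every Schwartz seminorm. The $\Pi_j$ are polynomials without constant term. By (14), $\Pi_1(z)=b\cdot z+\kappa[z,z,z]/6$.

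Put $A_n=\|r(G_n)\|_p^{p-1}\gtrsim1$. Since $r$ is $1$-Lipschitz,
$$|\nabla\varphi(\sqrt nz)|\lesssim A_n\big(\sqrt n(1+|z|)\big)^{p-1}.\tag{18}$$
The remainder therefore contributes $\mathcal O(A_nn^{(p-N-1)/2})=o(A_n)$.

By Gaussian integration by parts, the $j$th term contributes $n^{-(j-1)/2}\mathbb E[\nabla\varphi(G_n)\cdot v_j(Z)]$. Here $v_j$ is a polynomial vector field and $v_1=v_*$. By Hölder's inequality, the terms with $j\ge2$ are $\mathcal O(n^{-1/2}A_n)$. ∎

## Appendix D. Proofs of Lemma 2 and Proposition 2

Put $P_tf=e^{it\cdot h}Pf$ and $\phi_n(t)=\mathbb Ee^{it\cdot S_n}$. Lemma 4(i), applied to $f(x)e^{it\cdot y}$, gives
$$|P_t^nf|\lesssim e^{-cn|t|^2}V\qquad(|t|\le\eta,\ |f|\le V).\tag{19}$$

Multiplying and conjugating relations (5) shows that $H$ is a group. If $t\in H$, then $|P_t^nw|=1$ holds $\pi$-a.e. for all $n$. By (19), $H$ has no point with $0<|t|\le\eta$. So $H$ is discrete and has a linearly independent $\mathbb Z$-basis $(t_j)$, with phases $\theta_j$. Any $a$ with $t_j\cdot a=\theta_j$ for all $j$ has the property stated in Lemma 2.

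**Lemma 5.** *Fix $t\in\mathbb R^d$. Then $|\phi_n(t+\xi)|\lesssim e^{-cn|\xi|^2}$ for $\xi$ in a neighborhood of $0$. There is also a number $c_t$, equal to zero if $t\notin H$, such that for every $\xi$,*
$$e^{-int\cdot a}\phi_n(t+\xi/\sqrt n)\to c_te^{-\xi^\top\Sigma\xi/2}.$$

*Proof.* **Case 1: $t\notin H$.** The sequence $s_\ell=\sup_{|f|\le1}\pi|P_t^\ell f|$ is nonincreasing. For $|f|\le1$, (12) gives
$$|P_t^{j+\ell}f|\le P^j|P_t^\ell f|\le s_\ell+\mathcal O(q^j)V.$$
Hence $s_{2\ell+j}\le s_\ell^2+\mathcal O(q^j)$, and the limit of $s_\ell$ is $0$ or $1$.

Suppose that the limit is $1$. Choose $|f_\ell|\le1$ with $\pi|P_t^{2\ell}f_\ell|\to1$. We claim that $(P_t^\ell f_\ell)_\ell$ is precompact in $L^1(\pi)$.

The complex measure $\pi(dx)P_t^j(x,dx')$ is dominated by $\pi(dx)P^j(x,dx')$. The latter is within $\mathcal O(q^j)$ of $\pi\otimes\pi$ in total variation. The former is therefore the sum of a measure with bounded density relative to $\pi\otimes\pi$ and a measure of total variation $\mathcal O(q^j)$. The first part defines a Hilbert–Schmidt operator. So $\{P_t^jf:|f|\le1\}$ lies within $\mathcal O(q^j)$ of a compact subset of $L^1(\pi)$. Since $j$ is arbitrary, the claim follows.

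Let $w_0$ be a limit point, and put $w_j=P_t^jw_0$. As $P_t$ contracts $L^1(\pi)$, we have $\pi|w_j|=1$, and thus $|w_j|=1$ a.e., for every $j$. Equality in the triangle inequality forces
$$w_{j+1}(x_0)=e^{it\cdot h(x_0)}w_j(x_1)$$
almost surely under stationarity. The ratios $u_j=w_{j+1}/w_j$ therefore satisfy $u_j(x_0)=u_0(x_j)$ almost surely. Hence $|P^ju_0|=1$ a.e., and (12) gives $|\pi(u_0)|=1$. So $u_0$ is constant and (5) holds, a contradiction.

Thus $s_\ell\to0$. By truncation, $s_\ell':=\sup_{|f|\le V}\pi|P_t^\ell f|\to0$ as well. For $|f|\le V$,
$$|P_{t+\xi}^{2\ell}f|\le P^\ell|P_{t+\xi}^\ell f|\le\big(s_\ell'+2\,\pi(B_{\ell,|\xi|})+\mathcal O(q^\ell)\big)V.$$
This is at most $V/2$ for a large fixed $\ell$ and all small $\xi$. So $\phi_n$ decays exponentially, uniformly near $t$, which proves both claims.

**Case 2: $t\in H$.** By (5), $|P_{t+\xi}^n1|=|P_\xi^n\bar w|$ holds $\pi$-a.e. Condition at time $\lfloor n/2\rfloor$ and use (12) and (19). This gives $|\phi_n(t+\xi)|\lesssim e^{-cn|\xi|^2}+q^{n/2}$ for $|\xi|\le\eta$, which implies the first claim.

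By (12), relation (5) fails at step $j$ with probability $\mathcal O(q^j)$. So $M_n=e^{it\cdot(S_n-na)}w(x_n)$ is almost surely eventually equal to a random variable $M$. The quantity in the second claim is
$$\mathbb E\big[M_n\,e^{i\xi\cdot S_n/\sqrt n}\,\bar w(x_n)\big].$$
Let $\ell=\lfloor n^{1/4}\rfloor$. Replace $M_n$ by $M_\ell$, and delete the first $2\ell$ and the last $\ell$ summands of $S_n$. This costs $o(1)$. By the Markov property and (12), the expectation becomes
$$\mathbb EM_\ell\cdot\mathbb E_\pi e^{i\xi\cdot S_{n-3\ell}/\sqrt n}\cdot\pi(\bar w)+\mathcal O(q^\ell).$$
The CLT, which follows from (9), gives the claim with $c_t=\mathbb EM\,\pi(\bar w)$. ∎

Applying Lemma 5 at all $t\in\Lambda^*$ proves (6), where $\rho$ has Fourier coefficients $c_t$. This completes the proof of Lemma 2.

**Proof of Proposition 2.** Let $\gamma_n$ be the density of $G_n$, and define
$$\mu_n^*(dy)=|Q|\,\gamma_n(y)\sum_{l\in na+\Lambda}\rho(dy-l).$$
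Comparing cell by cell shows that $\mu_n^*$ is within $\mathcal O(n^{-1/2})$ of the law of $[G_n]_n+U'$ in total variation. By Poisson summation, its Fourier transform is
$$\phi_n^*(\xi)=\sum_{t\in\Lambda^*}c_te^{int\cdot a}e^{-n(\xi-t)^\top\Sigma(\xi-t)/2}.$$

Cover $B(0,2M)$ by finitely many neighborhoods from Lemma 5. Dominated convergence gives $\int_{B(0,2M)}|\phi_n-\phi_n^*|=o(n^{-d/2})$. By Fourier inversion, $(\operatorname{law}(S_n)-\mu_n^*)*\Psi_M$ is uniformly $o(n^{-d/2})$. Both measures are tight at scale $\sqrt n$, so this function tends to zero in $L^1$. Finally, $\|f-f*\Psi_M\|_\infty=\mathcal O(1/M)$ for $1$-Lipschitz $f$. Let $M\to\infty$. ∎

## Appendix E. Proofs of Theorem 3 and Corollary 2

Decrease $\eta$ so that $\Lambda^*\cap B(0,2\eta)=\{0\}$. Since $\Sigma\succ0$ and $\Sigma_n-\Sigma=\mathcal O(1/n)$, we have $\mathcal W_p(\mathcal N(0,\Sigma_n),\mathcal N(0,\Sigma))=\mathcal O(1/n)$. It therefore suffices to treat $\Sigma$.

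### E.1 Upper Bound

Let $(Z,U,D)$ be admissible with $\|D\|_p<\infty$. Write $U+D=U'+N$ with $U'\in Q$ and $N\in\Lambda$. Put
$$G_n'=[G_n]_n+U,\qquad T_n=G_n'+D.$$
The laws of $G_n$ and $G_n'$ give equal mass to every cell, and they are $\mathcal O(n^{-1/2})$ apart in total variation. Coupling them within cells gives $\mathcal W_p(G_n,G_n')\to0$. It remains to show that $\mathcal W_p(S_n,T_n)\to0$.

Fix $\varepsilon$ and apply Theorem 1 to the laws of $S_n$ and $T_n$. We obtain regular pairs $(\varphi,r)$, which depend on $n$. By (2), (9) and $\|T_n-G_n\|_p\lesssim1$, they satisfy $\|r(G_n)\|_p\lesssim1$. Since $\varepsilon$ is arbitrary, it is enough to prove that $\mathbb E\varphi(S_n)-\mathbb E\varphi(T_n)\to0$.

**High frequencies.** For $l\in\Lambda$, the law of $(Z,U')$ on the event $\{N=l\}$ has a density $f_l$ relative to $dz\,\rho(du)$. So $(Z+N/\sqrt n,U')$ has density $\sum_lf_l(z-l/\sqrt n,u)$. By continuity of translation in $L^1$, its law converges in total variation to that of $(Z,U')$. Since $T_n=[G_n+N]_n+U'$, Proposition 2 and (8) give
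$$\mathbb E\varphi^\sharp(S_n)-\mathbb E\varphi^\sharp(T_n)\to0.$$

**Low frequencies.** By a cutoff, the identity $\mathbb E[D\cdot\nabla g(Z)]=\mathbb E[v_*(Z)\cdot\nabla g(Z)]$ extends to bounded smooth $g$ with bounded gradient. Proposition 1 thus reads
$$\mathbb E\varphi^\flat(S_n)=\mathbb E\varphi(G_n)+\mathbb E[\nabla\varphi(G_n)\cdot D]+o(1).$$
Since $\varphi^\sharp*\Psi_{\eta/4}=0$, we have $|\mathbb E\varphi^\sharp(G_n)|\lesssim\|\gamma_n-\gamma_n*\Psi_{\eta/4}\|_{L^1}\to0$. Together with (4) and (8), this gives $\mathbb E\varphi^\flat(G_n')=\mathbb E\varphi(G_n)+o(1)$.

Define
$$F_n(z,y)=\nabla\varphi^\flat([\sqrt nz]_n+y)-\nabla\varphi(\sqrt nz),\qquad Y=U+\vartheta D,$$
where $\vartheta$ is an independent uniform variable on $[0,1]$. The preceding facts give
$$\mathbb E\varphi^\flat(T_n)-\mathbb E\varphi^\flat(S_n)=\mathbb E[F_n(Z,Y)\cdot D]+o(1).\tag{20}$$

We first show that $\int g(z)F_n(z,y)\,dz\to0$ for fixed $y$ and $g\in C_c^\infty$. The integrals of $r(\sqrt nz)^{p-1}$ over a fixed ball are bounded in $n$. So in the term containing $\varphi^\flat$, we may replace $g(z)$ by $g(([\sqrt nz]_n+y)/\sqrt n)$ at a cost of $\mathcal O(n^{-1/2})$. That term then equals $\int\nabla\varphi(\sqrt nz)\tilde g_n(z)\,dz$, where
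$$\tilde g_n(z)=|Q|\sum_{l\in na+\Lambda}g\Big(\frac{l+y}{\sqrt n}\Big)\Psi_\eta(l+y-\sqrt nz).$$
By Poisson summation and the choice of $\eta$, $|Q|\sum_{l\in\Lambda}\Psi_\eta(l+x)=1$ for every $x$. Hence $|\tilde g_n-g|\lesssim n^{-1/2}$. Outside a fixed ball, $|\tilde g_n(z)|\lesssim(\sqrt n|z|)^{-M}$ for every $M$. With (18), this proves the assertion.

The variables $F_n(Z,y)$ are bounded in $L^{p/(p-1)}$, read as $L^\infty$ when $p=1$. By density and conditioning on $Z$, it follows that $\mathbb E[F_n(Z,y)\cdot D']\to0$ for every $D'\in L^p$. Consequently $\mathbb E[F_n(Z,Y')\cdot D]\to0$ whenever $Y'$ takes finitely many values. Finally, (8) gives
$$|F_n(Z,Y)-F_n(Z,Y')|\lesssim\min\{1,|Y-Y'|\}\,\big(r(G_n)+|Y|+|Y'|\big)^{p-1}.$$
Approximate $Y$ by such $Y'$ in $L^p$. By Hölder's inequality, the error is $\mathcal O(\|D\min\{1,|Y-Y'|\}\|_p)$ uniformly in $n$, which can be made arbitrarily small.

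So (20) tends to zero, and $\limsup_n\mathcal W_p(S_n,G_n)\le\mathsf C_p$.

### E.2 Lower Bound

Let $L_*=\liminf_n\mathcal W_p(S_n,G_n)$, which is finite by (9). Couple $S_n$ optimally with $\sqrt nZ_n$, where $Z_n\sim\mathcal N(0,\Sigma)$. Put
$$U_n=\sqrt nZ_n-na\bmod\Lambda,\qquad D_n=S_n-\sqrt nZ_n.$$
Along a subsequence, $\|D_n\|_p\to L_*$ and $(Z_n,U_n,D_n)\Rightarrow(Z,U,D)$, with $\|D\|_p\le L_*$. Condition 1 of admissibility follows from the Gaussian characteristic function. Condition 2 follows from (6).

Let $g\in C_c^\infty$. Apply Proposition 1 to $\varphi(y)=\sqrt n\,g(y/\sqrt n)$ and $r=1$, and note that $|\varphi^\sharp|\lesssim n^{-1/2}$. We obtain
$$\mathbb E\Gamma_n\to\mathbb E[v_*(Z)\cdot\nabla g(Z)],\qquad\Gamma_n:=\sqrt n\big(g(Z_n+D_n/\sqrt n)-g(Z_n)\big).$$
Also $|\Gamma_n|\le\|\nabla g\|_\infty|D_n|$ and $(\Gamma_n,D_n)\Rightarrow(D\cdot\nabla g(Z),D)$. Fatou's lemma, applied to $\|\nabla g\|_\infty|D_n|\pm\Gamma_n$, gives
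$$\big|\mathbb E[(v_*(Z)-D)\cdot\nabla g(Z)]\big|\le\delta\,\|\nabla g\|_\infty,\qquad\delta:=\liminf\mathbb E|D_n|-\mathbb E|D|.\tag{21}$$

**Case $p>1$.** Uniform integrability gives $\delta=0$. The triple is admissible, and so $\mathsf C_p\le L_*$.

**Case $p=1$.** Here $\delta=L_*-\mathbb E|D|$ may be positive, and we repair the triple with lattice jumps. Let $\gamma$ be the density of $Z$. Let $\mathcal V_0$ be the closed subspace of fields in $L^1(\gamma)$ that annihilate all gradients of $C_c^\infty$ functions. It contains $f/\gamma$ for every smooth, compactly supported, divergence-free field $f$. Its annihilator in $L^\infty$ therefore consists of curl-free fields, that is, of gradients of Lipschitz functions.

Inequality (21) extends to Lipschitz $g$ by truncation, a slowly varying cutoff and mollification. By the Hahn–Banach theorem, $v_*-\mathbb E[D\mid Z=\cdot\,]$ lies within distance $\delta$ of $\mathcal V_0$. So for each $\varepsilon>0$, it is congruent modulo $\mathcal V_0$ to a field $u$ with $\mathbb E|u(Z)|\le\delta+\varepsilon$.

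Lattice directions are dense in the sphere. Hence there are finitely many $l_i\in\Lambda$ and measurable $c_i\ge0$ with
$$u=\sum_ic_il_i,\qquad\sum_ic_i|l_i|\le(1+\varepsilon)|u|.$$
Given $(Z,U,D)$, let $N_i$ be Poisson with mean $c_i(Z)$. Then $(Z,U,D+\sum_iN_il_i)$ is admissible. Thus $\mathsf C_1\le\mathbb E|D|+(1+\varepsilon)(\delta+\varepsilon)$. Letting $\varepsilon\to0$ gives $\mathsf C_1\le L_*$, and Theorem 3 is proved. ∎

### E.3 Proof of Corollary 2

For an admissible triple, put $v(Z)=\mathbb E[D\mid Z]$. Then $v\in\mathcal V$.

**(a)** Jensen's inequality gives $\|D\|_p\ge\|v(Z)\|_p$. Conversely, when $\rho$ is uniform, $D=v(Z)$ is admissible for every $v\in\mathcal V$.

**(b)** Given $Z$, the point $U+v(Z)$ is uniform and $U+D$ has law $\rho$. Hence
$$\mathbb E|D|^2=\mathbb E|v(Z)|^2+\mathbb E|D-v(Z)|^2\ge\mathbb E|v(Z)|^2+\mathcal W_{2,\mathbb T}^2(\mathrm{Unif},\rho).$$
Conversely, let $(U_0,U_0+D_0)$ be an optimal coupling on the torus, independent of $Z$, with $D_0\in\mathbb R^d$ of minimal length. Then $\mathbb ED_0=0$, since otherwise shifting $U_0$ by $\mathbb ED_0$ would lower the cost. For any $v\in\mathcal V$, the triple $(Z,U_0-v(Z),v(Z)+D_0)$ is admissible and attains equality.

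It remains to minimize $\mathbb E|v(Z)|^2$. Let $H_{ijk}=-\partial_{ijk}\gamma/\gamma$, and put
$$g_0(z)=b\cdot z+\frac16\sum_{i,j,k}\frac{\kappa_{ijk}H_{ijk}(z)}{\lambda_i^{-1}+\lambda_j^{-1}+\lambda_k^{-1}}.$$
The denominator is the eigenvalue of $H_{ijk}$ for the operator $g\mapsto-\gamma^{-1}\operatorname{div}(\gamma\nabla g)$. Integration by parts therefore shows that $\nabla g_0\in\mathcal V$.

Being the gradient of a polynomial, $\nabla g_0$ is orthogonal to differences of square-integrable fields in $\mathcal V$. It is thus the minimizer. Taking $g=g_0$ in (7), by a cutoff, gives
$$\mathbb E|\nabla g_0(Z)|^2=|b|^2+\frac16\sum_{i,j,k}\kappa_{ijk}\,\partial_{ijk}g_0,\qquad\partial_{ijk}g_0=\frac{\kappa_{ijk}}{\lambda_i\lambda_j+\lambda_j\lambda_k+\lambda_k\lambda_i}.$$

**(c)** If the three conditions hold, then $D=0$ is admissible. Conversely, suppose that admissible displacements tend to zero in $L^p$. Then $\rho$ is uniform, and the right side of (7) vanishes for every $g$. Testing with $g(z)=e^{it\cdot z}$, by a cutoff, gives $b=0$ and $\kappa=0$. ∎
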